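\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BK{\mathbb K}
\def\BL{\mathbb L}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\pt{\partial}

\begin{document}
\title[The linear term in the degree of the colored Jones polynomial]{The linear
term in the degree of the colored Jones polynomial is nonpositive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree of the $n$-th colored Jones polynomial of a knot is eventually a
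quadratic quasi-polynomial in $n$. We prove the conjecture of Kalfagianni and
Tran that, for a nontrivial knot, its linear coefficient is nonpositive and
vanishes only in the presence of an essential annulus. In fact it is at most
$-1/12$ unless the knot is a torus knot or a cable. Consequently the span of the
colored Jones polynomial of every nontrivial knot grows quadratically. The proof
constructs a recursion whose characteristic roots are bounded by Euler
characteristics of surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The degree of the colored Jones polynomial}

By a theorem of Garoufalidis and L\^e \cite{GL}, the colored Jones polynomials
$J_K(n)\in\BZ[q^{\pm1/2}]$ of a knot $K\subset S^3$ form a $q$-holonomic
sequence. Here $n$ is the dimension of the color, and the unknot has the value
$[n]$, where
$$
\{n\}=q^{n/2}-q^{-n/2},\qquad [n]=\{n\}/\{1\},\qquad
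\{n\}!=\{1\}\{2\}\cdots\{n\}.
$$
It follows \cite{Ga:degree} that for large $n$ the highest degree of $J_K(n)$ is
$$
d_+J_K(n)=a_K(n)n^2+b_K(n)n+c_K(n),
$$
with periodic functions $a_K,b_K,c_K:\BZ\to\BQ$. The lowest degree $d_-J_K(n)$
has the same form, with coefficients $a^*_K,b^*_K,c^*_K$. The unknot has
$b_K=1/2$, and a torus knot of suitable chirality has $b_K=0$. One is led to ask:
\begin{itemize}
\item Can $b_K(n)$ be positive for a nontrivial knot?
\item For which knots can it vanish?
\end{itemize}
Kalfagianni and Tran proposed an answer in 2015.

\begin{conjecture}\cite[Conj.5.1]{KT}
\label{conj.KT}
If $K$ is nontrivial, then $b_K(n)\le0$ for all $n$. If equality holds for some
$n$, then the exterior of $K$ contains an essential annulus.
\end{conjecture}

We prove this conjecture, with a uniform gap, in Theorem \ref{thm.1}.

Our plan resembles that of Garoufalidis's work on the colored HOMFLY polynomial
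\cite{Ga:homfly}. There, crossings are replaced by sums that are
$q$-hypergeometric in the colors. A recursion is then deduced from a reduction
algorithm that is uniform in the colors and in an auxiliary parameter, which is
specialized at the end. We run such an algorithm with one parameter for each
factorial and each summation variable, and we keep track of the leading
coefficient of the recursion that it produces.

\subsection{Degrees and surfaces}

The Slope Conjecture \cite{Ga:slopes} asks for an essential surface of slope
$4a_K(n)$. The Strong Slope Conjecture \cite[Conj.1.6]{KT} asks in addition that
its Euler characteristic per sheet be a value of $2b_K$. Conjecture \ref{conj.KT}
was verified in \cite{KT} for iterated cables of adequate knots, iterated torus
knots, the pretzel knots $(-2,3,p)$ and 2-fusion knots, among others. Degrees
were later computed for graph knots \cite{BMT1}, for many Whitehead doubles
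\cite{BMT2} and for many Montesinos knots \cite{GLV}.

As far as we know, the published cases all rest on a computation of the degree.
The obstacle in general is that the leading terms of a state sum may cancel, see
\cite{LV}. The bound below holds however much cancellation takes place.

\subsection{$q$-hypergeometric sums and their vertices}
\label{sub.terms}

Let $\Gamma$ be a coset of a lattice of full rank in $\BQ^{1+d}$, whose first
coordinate $n$ is an integer. Let $Q$ be a quadratic form, let $\Lambda$ and
$A_j$ be linear forms, and let $c_j$ be constants, all rational. Here $j$ runs
over a finite set $I=I_+\sqcup I_-$, and $A_j+c_j$ is an integer on $\Gamma$. A
{\em term} is a function on $\Gamma$ of the form
\begin{equation}
\label{eq.term}
T(x)=\pm\, q^{Q(x)+\Lambda(x)}\,
\frac{\prod_{j\in I_+}\{-1-A_j(x)-c_j\}!}{\prod_{j\in I_-}\{A_j(x)+c_j\}!},
\end{equation}
with a sign that is periodic in $x$. We put $T(x)=0$ unless all factorials in the
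denominator have nonnegative arguments. We require that
\begin{itemize}
\item this condition leaves finitely many $x$ for each $n$, and makes the
arguments in the numerator nonnegative,
\item the forms $A_j$ have no common zero other than $0$.
\end{itemize}
The {\em sum} of $T$ is the sequence $J(n)=\sum_kT(n,k)$.

Fix $a\in\BQ$, and write $Q(\cdot,\cdot)$ for the symmetric bilinear form with
$Q(u,u)=Q(u)$. Let $W$ be the space of all $w=(u,\nu)\in\BR^{1+d}\times\BR^I$
that satisfy the following equation between linear forms:
\begin{equation}
\label{eq.W}
2Q(u,\cdot)+\sum_j\nu_jA_j=2a\,n(u)\,n .
\end{equation}
Put $n(w)=n(u)$ and $e_j(w)=\nu_j+|A_j(u)|/2$. We call $w$ {\em admissible} if
$e_j(w)\ge0$ and $e_j(w)A_j(u)=0$ for all $j$. Its {\em exponent} is then
$$
B(w)=\Lambda(u)+\sum_j\Big(c_j+\frac12\Big)\nu_j-\frac12\sum_je_j(w).
$$
For admissible $w$, let $C_w$ be the set of $(u',\nu')\in W$ such that each pair
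$(A_j(u'),\nu'_j)$ is a nonnegative multiple of $(A_j(u),\nu_j)$. It is a pointed
rational polyhedral cone of admissible points, and only finitely many such cones
occur.

A {\em vertex} is an admissible $w$ such that $n(w)=1$ and $C_w$ is a ray. The
vertices are rational and finite in number. If $w$ is admissible and $n(w)>0$,
then $n$ is positive on some extreme ray of $C_w$, so $C_w$ contains a vertex.

\subsection{Our results}

\begin{theorem}
\label{thm.1}
Let $K$ be a nontrivial knot in $S^3$.
\newline
{\rm (a)} We have $b_K(n)\le0$ for all $n$.
\newline
{\rm (b)} If $K$ is neither a torus knot nor a cable knot, then $b_K(n)\le-1/12$
for all $n$.
\end{theorem}

Torus knots and cables have essential annuli, so Conjecture \ref{conj.KT}
follows.

\begin{corollary}
\label{cor.span}
If $K$ is nontrivial, then $a_K(n)>a^*_K(n)$ for all $n$. Thus a knot is
nontrivial if and only if the span of $J_K(n)$ grows quadratically.
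\end{corollary}

\begin{proof}
Theorem \ref{thm.1} for $K$ and its mirror image gives $b_K\le0\le b_K^*$. If
$a_K=a_K^*$ on a residue class, the span is therefore bounded on that class. But
$J_K(n)$ is a nonzero multiple of $[n]$, so its span is at least $n-1$.
\end{proof}

\begin{remark}
The cabling theorem \cite[Thm.1.3]{KT} and the main theorems of \cite{BMT2}
assume a sign for the linear coefficient. For nontrivial knots that assumption
can now be dropped.
\end{remark}

The algebraic half of the proof makes no mention of knots.

\begin{theorem}
\label{thm.2}
Let $J$ be the sum of a term. Suppose that $d_+J(n)=an^2+bn+c$ for all large $n$
in an arithmetic progression. Then there is a vertex $w$, for this value of $a$,
with $B(w)\ge b$.
\end{theorem}

We prove Theorem \ref{thm.2} in Section \ref{sec.rec}. In Section \ref{sec.surf}
we turn a vertex of the $R$-matrix state sum into a surface, which gives Theorem
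\ref{thm.1}(a). Part (b) is proved in Section \ref{sec.thin}. We do not claim,
and do not need, that this surface is essential.

\begin{remark}
Several ideas come from elsewhere. Recursions free of the summation variables are
those of Sister Celine and Wilf--Zeilberger \cite{WZ}. The filtration in Section
\ref{sec.rec} imitates the theory of $b$-functions \cite{Ka,Sa}. The termination
argument goes back to Bieri--Strebel \cite{BS}, and a related reduction for skein
modules appears in \cite{BD}. Detcherry--Garoufalidis \cite{DG} derived gluing
equations from the $R$-matrix summand; Lemma \ref{lem.eq} is a piecewise linear
counterpart. Euler characteristics of normal surfaces occur as degrees in the 3D
index \cite{GHHR}. Our surfaces are described by their levels as in \cite{HT}, in
coordinates like those of \cite{Dy}. Section \ref{sec.thin} combines Gabai's thin
position \cite{Gab} with the parallel arc argument of Gordon--Litherland
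\cite{GoLi}, much as in \cite{Ri}.
\end{remark}

\section{Recursions, reductions and exponents}
\label{sec.rec}

\subsection{A module with parameters}

After multiplying $T$ by $q^{-an^2}$ we may assume that $a=0$. Choose $N$ so that
translation by $\Gamma_0=N\BZ^{1+d}$ preserves $\Gamma$, the sign in
\eqref{eq.term} and the given progression, and so that
$A_j(\Gamma_0)\subset2\BZ$. Choose $D$ so that the forms $A_j/2$ and
$2Q(u,\cdot)$, for $u\in\Gamma_0$, have coefficients in $\frac1D\BZ$.

Let $\BL$ be the lattice of pairs $v=(\alpha,\gamma)$, where $\alpha$ is a linear
form with coefficients in $\frac1D\BZ$ and $\gamma\in\BZ^I$. Define
$$
\iota:\Gamma_0\to\BL,\qquad \iota(u)=\big(2Q(u,\cdot),(A_j(u))_j\big).
$$
We view $w=(u,\nu)$ as the linear form $w(v)=\alpha(u)+\sum_j\nu_j\gamma_j$ on
$\BL$. Then $W$ is the annihilator of $\iota(\Gamma_0)$.

Define rational functions $\rho_i$, for $i\in\BZ$, by
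$$
\rho_0=1,\qquad \rho_{i-1}(X)=(q^{i/2}X-q^{-i/2}X^{-1})\rho_i(X).
$$
They satisfy $\rho_{i+i'}(X)=\rho_i(X)\rho_{i'}(q^{i/2}X)$. Let
$\BK=\bigcup_i\BQ(q^{1/i})$, and let $s_j$, for $j\in I$, be indeterminates. In
the field of rational functions over $\BK$ in the $s_j$ and the $q^{x_i/D}$, put
$$
X_j=s_jq^{(A_j(x)+c_j)/2},\qquad g_v=q^{\alpha(x)}\prod_j\rho_{\gamma_j}(X_j).
$$
Thus $g_0=1$. With $1_j$ the $j$-th unit vector, we have
\begin{equation}
\label{eq.three}
g_{v-(0,1_j)}=\tau\, g_{v+(A_j/2,0)}-\tau^{-1}g_{v-(A_j/2,0)},
\qquad \tau=s_jq^{(\gamma_j+c_j)/2}.
\end{equation}
The formula $(S_ug)(x)=q^{Q(u)+\Lambda(u)}g_{\iota(u)}(x)\,g(x+u)$ defines an
action of $\Gamma_0$, and
\begin{equation}
\label{eq.shift}
S_ug_v=q^{\alpha(u)+Q(u)+\Lambda(u)}g_{v+\iota(u)} .
\end{equation}

Let $\cA$ be the Laurent polynomial ring over $\BK$ in the $s_j$ and in the
shifts $S_{u_1},\dots,S_{u_d}$, where the $u_i$ form a basis of
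$\Gamma_0\cap\{n=0\}$. These are our parameters. Let $\cO$ be the local ring of
$\cA$ at the point where all of them equal $1$, and let $\cK$ be its field of
fractions. Let $\cN_0$ be the $\cA$-module spanned by the $g_v$, and put
$\cN=\cO\otimes_\cA\cN_0$.

\begin{lemma}
\label{lem.tf}
$\cN$ is a torsion-free $\cO$-module.
\end{lemma}

\begin{proof}
Suppose that $fg=0$, with $f\in\cA$ and $g\in\cN_0$ nonzero. Scale both by
elements of $\BK$ so that they have finite nonzero values at $q=1$, the $s_j$ and
$q^{x_i/D}$ being held fixed. At $q=1$ the operator $S_u$ becomes multiplication
by
$$
q^{2Q(u,x)}\prod_j(X_j-X_j^{-1})^{-A_j(u)}.
$$
So these functions, for $u=u_1,\dots,u_d$, are algebraically dependent over
$\BQ(s)$. Their logarithmic Jacobian is the matrix of the quadratic form
$$
2Q-\frac12\sum_j\frac{X_j+X_j^{-1}}{X_j-X_j^{-1}}\,A_j^2
$$
on $\{n=0\}$. This form is nondegenerate, since the $X_j$ are independent and
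$\sum_jA_j^2$ is positive definite. That is a contradiction.
\end{proof}

\subsection{The reduction algorithm}

Call $\omega=(u,\nu)\in W$ {\em integral} if $u\in\Gamma_0$ and $\nu\in\BZ^I$,
and in that case put $Z_\omega=S_u\prod_js_j^{-2\nu_j}$. The next lemma provides
rules that are uniform in $v$.

\begin{lemma}
\label{lem.rules}
Let $w\in W$.
\newline
{\rm (a)} If $w$ is not admissible, there is a finite set $\Sigma\subset\BL$ on
which $w<0$, such that $g_v\in\sum_{\sigma\in\Sigma}\cA\,g_{v+\sigma}$ for all
$v$.
\newline
{\rm (b)} If $w$ is admissible and $\omega\in C_w$ is integral, there is a finite
set $\Sigma\subset\BL$ on which $w<0$, such that for all $v$
$$
\big(Z_\omega-q^{\omega(v)+B(\omega)}\big)\,g_v\in
\sum_{\sigma\in\Sigma}\cA\,g_{v+\sigma}.
$$
\end{lemma}

\begin{proof}
Write $w=(u',\nu')$. On the three indices in \eqref{eq.three}, $w$ exceeds $w(v)$
by $-\nu'_j$, $A_j(u')/2$ and $-A_j(u')/2$. Admissibility says that, for every
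$j$, the largest of these numbers occurs at least twice. If this fails for some
$j$, solving \eqref{eq.three} for the largest term gives (a).

For (b), write $\omega=(u,\nu)$, and let $\equiv$ denote equality up to terms of
smaller $w$-weight. Equation \eqref{eq.three} gives the following steps
$\delta_j$, each with $w(\delta_j)=0$.
\begin{itemize}
\item If $\pm A_j(u')>0$, put $\delta_j=(\pm A_j/2,1_j)$ and
$m_j=A_j(u)=\mp2\nu_j$. Then
$g_{v+\delta_j}\equiv\pm(s_jq^{(\gamma_j+1+c_j)/2})^{\mp1}g_v$.
\item If $e_j(w)>0$, put $\delta_j=(A_j,0)$ and $m_j=-\nu_j$. Then $A_j(u)=0$ and
$g_{v+\delta_j}\equiv s_j^{-2}q^{-\gamma_j-c_j}g_v$.
\end{itemize}
For all other $j$ we have $A_j(u)=\nu_j=0$. So \eqref{eq.W} says that
$\iota(u)=\sum_jm_j\delta_j$. In the first case $m_j$ is even, and in both cases
$m_j$ steps along $\delta_j$ produce the factor
$$
s_j^{2\nu_j}\,q^{\nu_j(\gamma_j+c_j+\frac12+\frac12A_j(u))-\frac12e_j(\omega)}.
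$$
Insert these factors in \eqref{eq.shift}, and use
$Q(u)=-\frac12\sum_j\nu_jA_j(u)$, which follows from \eqref{eq.W}. The result is
$Z_\omega g_v\equiv q^{\omega(v)+B(\omega)}g_v$. The finitely many neglected terms
have indices $v+\sigma$, with $\sigma$ independent of $v$.
\end{proof}

Fix a multiple $p$ of $N$ such that $p\omega$ is integral for every vertex
$\omega$. Put
$$
L=S_{(p,0)},\qquad t=q^{-n/D},\qquad \cR=\cO[L^{\pm1}]\langle t\rangle,
\qquad Lt=q^{-p/D}tL .
$$
The ring $\cR$ is Noetherian, contains $\cO$ in its center, and acts on $\cN$.
For a vertex $\omega$, the operator $Z_{p\omega}$ is $L$ times a monomial in the
parameters. Different vertices give different monomials.

\begin{lemma}
\label{lem.filt}
There are a discrete subgroup $\Xi\subset\BQ$, a constant $C$, and an increasing
exhaustive filtration $(U_y)_{y\in\Xi}$ of $\cN$ by $\cR$-modules, with the
following properties.
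\newline
{\rm (a)} $1\in U_0$, $tU_y=U_{y-1/D}$, and $U_0$ is finitely generated over
$\cR$.
\newline
{\rm (b)} $U_y/U_{<y}$ is annihilated by the product of the operators
$Z_{p\omega}-q^{p\xi}$, over all vertices $\omega$ and all $\xi\in\Xi$ with
$|\xi-y|\le C$.
\end{lemma}

\begin{proof}
Since the $A_j$ have no common zero, the vector $(n,0)\in\BL$ is not in the span
of $\iota(\Gamma_0)$. So there is a rational $w_0\in W$ with $n(w_0)=1$. Put
$W_0=W\cap\{n=0\}$. Choose a rational inner product on $W$ for which $w_0$ is a
unit vector orthogonal to $W_0$. For $v\in\BL$, define $\bar v\in W_0$ by
$\langle w,\bar v\rangle=w(v)$ for all $w\in W_0$. For a rational $0<\eta\le1$ put
$$
\Psi(v)=w_0(v)+\frac\eta2|\bar v|^2,\qquad w_v=w_0+\eta\bar v .
$$
Then $|w_v|\ge1$ and
\begin{equation}
\label{eq.Psi}
\Psi(v+\sigma)=\Psi(v)+w_v(\sigma)+\frac\eta2|\bar\sigma|^2 .
\end{equation}

To each $w$ in the compact hemisphere $\{|w|=1,\ n(w)\ge0\}$ we attach a rule from
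Lemma \ref{lem.rules}, with its set $\Sigma_w$, as follows.
\begin{itemize}
\item If $w$ is not admissible, take rule (a).
\item If $w$ is admissible and $n(w)>0$, take rule (b) for $p\omega$, where
$\omega\in C_w$ is a vertex.
\item If $w$ is admissible and $n(w)=0$, take rule (b) for an integral
$\omega\in C_w\cap W_0$ with $\langle\omega,w\rangle>0$.
\end{itemize}
Choose a neighborhood $\Omega_w$ of $w$ in the hemisphere whose elements are
uniformly negative on $\Sigma_w$. If $n(w)>0$, we also keep $n$ bounded away from
$0$ on $\Omega_w$. If $n(w)=0$ and $w_v/|w_v|$ is near $w$, then $\bar v$ is long
and its direction is near $w$, whatever $\eta$ is. So in this case we can arrange
that $w_v/|w_v|\in\Omega_w$ implies
$$
|\bar v+\bar\sigma|<|\bar v| \text{ for }\sigma\in\Sigma_w,
\qquad\text{and}\qquad \omega(v)+B(\omega)>0 \text{ if $w$ is admissible}.
$$
The last inequality makes $Z_\omega-q^{\omega(v)+B(\omega)}$ a unit of $\cO$.

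Cover the hemisphere by finitely many $\Omega_w$. Apply to each $g_v$ the rule of
one of these sets that contains $w_v/|w_v|$. By \eqref{eq.Psi}, if $\eta$ is small
enough, then $\Psi(v+\sigma)<\Psi(v)$ for all the $\sigma$ that occur. Fix such an
$\eta$. There is then an $R$ such that, for $|\bar v|>R$, the rule comes from a
$w$ with $n(w)=0$. It expresses $g_v$ over $\cO$ by elements for which both $\Psi$
and $|\bar v|$ are smaller.

Let $\Xi$ be generated by the values of $\Psi$ and of $\omega(\cdot)+B(\omega)$,
for all vertices $\omega$. Let $U_y$ be the $\cO$-span of the $g_v$ with
$\Psi(v)\le y$. It is stable under $L^{\pm1}$ by \eqref{eq.shift}, and
$tU_y=U_{y-1/D}$. By induction on $|\bar v|$, it is spanned by those of its
generators that have $|\bar v|\le R$. These $v$ lie in finitely many cosets of the
lattice generated by $\iota(\Gamma_0\cap\{n=0\})$, $\iota(p,0)$ and $(n/D,0)$.
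This proves (a).

If $\Psi(v)=y$, then either $g_v\in U_{<y}$, or $|\bar v|\le R$ and
$(Z_{p\omega}-q^{p\xi})g_v\in U_{<y}$ for a vertex $\omega$ and
$\xi=\omega(v)+B(\omega)$. In the second case
$$
\xi-y=\langle\omega-w_0,\bar v\rangle+B(\omega)-\frac\eta2|\bar v|^2
$$
is bounded. This proves (b).
\end{proof}

\subsection{The exponents of the generator}

Lemma \ref{lem.filt} bounds the exponents $\xi$ only up to the unknown constant
$C$. The parameters allow us to remove it.

Put $\Pi_\xi=\prod_\omega(Z_{p\omega}-q^{p\xi})$, the product being over all
vertices. For $\xi\ne\xi'$, the elements $\Pi_\xi$ and $\Pi_{\xi'}$ generate the
unit ideal of $\cO[L^{\pm1}]$, because their roots in $L$ differ by units of
$\cO$. Hence $U_{y'}/U_y$ is the direct sum of its $\xi$-parts, the $\xi$-part
being the kernel of a high power of $\Pi_\xi$. By Lemma \ref{lem.filt}(b), the
natural maps identify the $\xi$-parts for all $y<\xi-C$ and $y'>\xi+C$. Call this
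module $\cN_\xi$, and let $\pi_\xi:\cN\to\cN_\xi$ be the projection.

\begin{lemma}
\label{lem.exp}
{\rm (a)} $\cN_\xi$ is a torsion-free $\cO$-module.
\newline
{\rm (b)} If $\xi>B(\omega)$ for every vertex $\omega$, then $\pi_\xi(1)=0$.
\end{lemma}

\begin{proof}
(a) Let $f\in\cO$ be nonzero. The $\cR$-module $f\cN\cap U_0$ is finitely
generated, so it lies in $fU_i$ for some integer $i\ge0$. Multiply by powers of
$t$ and use Lemma \ref{lem.tf}. We find that $fg\in U_{y-i}$ implies $g\in U_y$,
for every integer $y$. Take $y<\xi-C$. An element of $\cN_\xi$ killed by $f$ is
represented in $U_{y'}/U_{y-i}$ by some $g$ with $fg\in U_{y-i}$. So it vanishes
in $U_{y'}/U_y$, and is zero.

(b) The space $\cK\otimes\cN_\xi$ is the direct sum, over the vertices $\omega$,
of the generalized kernels of $Z_{p\omega}-q^{p\xi}$. Say that $(\omega,\xi)$
{\em occurs} in $g\in\cK\otimes\cN$ if the corresponding component of $\pi_\xi(g)$
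is nonzero. It fails to occur exactly when, for every $y$, some polynomial in
$\cK[L]$ prime to $Z_{p\omega}-q^{p\xi}$ sends $g$ into $\cK U_y$. Let
$\xi_\omega(g)$ be the largest $\xi$ for which $(\omega,\xi)$ occurs, or $-\infty$
if there is none. It exists by Lemma \ref{lem.filt}(b). We claim that
\begin{equation}
\label{eq.linear}
\xi_\omega(g_v)=\xi_\omega(1)+\omega(v).
\end{equation}

For $v=(\alpha,\gamma)$, let $\Theta_v$ be the operator that substitutes
$q^{\gamma_j/2}s_j$ for each $s_j$ and then multiplies by $g_v$. It commutes with
$t$, has inverse $\Theta_{-v}$, and satisfies
$$
\Theta_vg_{v'}=g_{v+v'},\qquad \Theta_vs_j=q^{\gamma_j/2}s_j\Theta_v,\qquad
S_u\Theta_v=q^{\alpha(u)}\Theta_vS_u .
$$
So it extends to a semilinear automorphism of $\cK\otimes\cN$, and
$Z_{p\omega}\Theta_v=q^{p\,\omega(v)}\Theta_vZ_{p\omega}$. Since $U_0$ is finitely
generated, $\Theta_v$ and its inverse shift the filtration $\cK U_y$ by a bounded
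amount. By the criterion above, $(\omega,\xi)$ occurs in $g$ if and only if
$(\omega,\xi+\omega(v))$ occurs in $\Theta_vg$. This proves \eqref{eq.linear}.

Suppose that $\xi=\xi_\omega(1)$ is finite. Apply Lemma \ref{lem.rules}(b) with
$w=\omega$, the integral point $p\omega$, and $v=0$. By \eqref{eq.linear},
$(\omega,\xi)$ occurs in none of the $g_\sigma$. So the $(\omega,\xi)$-component
of $1$ is killed by $Z_{p\omega}-q^{pB(\omega)}$, and therefore $\xi=B(\omega)$.
Under the hypothesis of (b), then, $\pi_\xi(1)$ vanishes in $\cK\otimes\cN_\xi$.
By (a), it vanishes in $\cN_\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.2}}

Suppose that $B(\omega)<b$ for every vertex $\omega$. The $\cR$-module
$(\cR[t^{-1}]\cdot1)\cap U_0$ is finitely generated. Hence
$(\cR[t^{-1}]\cdot1)\cap U_y\subset t\cR\cdot1$ for all sufficiently negative
$y$. Take such a $y$ with $y<b-C$. By Lemma \ref{lem.exp}(b), a product $\Pi$ of
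operators $\Pi_\xi$ with $\xi<b$ sends $1$ into $U_y$. So
$$
(\Pi-tP)\cdot1=0\qquad\text{for some }P\in\cR .
$$
Clear denominators by an element of $\cA$ whose value is $1$ when all parameters
are $1$. The resulting operator is a combination of shifts $S_u$, with
coefficients in $\BK[s^{\pm1},t]$.

For $x\in\Gamma$ put $z_j=A_j(x)+c_j\in\BZ$ and
$$
T_s(x)=\pm\,q^{Q(x)+\Lambda(x)}\prod_{j\in I_-}\rho_{z_j}(s_j)
\prod_{j\in I_+}(-1)^{z_j+1}\rho_{z_j+1}(q^{-1/2}s_j),
$$
with the sign of \eqref{eq.term}. Then $T_s(x+u)=(S_u1)(x)\,T_s(x)$ for
$u\in\Gamma_0$. So our operator annihilates $T_s$, when $S_u$ acts by ordinary
translation.

Set $s_j=1$ for $j\in I_-$. This creates no pole, and it kills $T_s(x)$ unless
$z_j\ge0$ for all $j\in I_-$. At the remaining points $z_j\le-1$ for $j\in I_+$.
So we may now set the other $s_j$ equal to $1$, and $T_s$ becomes $T$. Summing
over all $x$ with a given $n$, we obtain a recursion
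$$
\prod_i(L-q^{p\xi_i})\,J=t\,\bar PJ,\qquad \xi_i<b,\quad
\bar P\in\BK[L^{\pm1}]\langle t\rangle ,
$$
where $(LJ)(n)=J(n+p)$.

On the given progression $d_+J(n)=bn+c$ for large $n$. As $\xi_i<b$, each factor
on the left raises this degree by exactly $pb$. The right side has degree at most
$(b-1/D)n+O(1)$. This contradiction proves the theorem. \qed

\section{States, arcs and surfaces}
\label{sec.surf}

\subsection{The state sum}

Put $K$ in Morse position for a height function, and project it generically to a
vertical plane. Mark at least two points, called {\em switches}, that divide $K$
alternately into {\em over arcs} and {\em under arcs}. We require that all
overpasses and all extrema lie on over arcs, and all underpasses on under arcs.
Crossings, extrema and switches are placed at distinct heights. They cut the
diagram into {\em segments}.

A {\em state} labels each segment by an integer $h\equiv n-1\pmod 2$, and each
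crossing by an integer $k$. Write $h^\pm=(n-1\pm h)/2$. The constraints and the
local weights are as follows, read from bottom to top.
\begin{itemize}
\item At a crossing, the over strand changes from $h_1$ to $h_1'=h_1+2k$, and the
under strand from $h_2$ to $h_2'=h_2-2k$. Put $\epsilon=1$ if the over strand
moves to the right, and $\epsilon=-1$ otherwise. The weight is
$$
\frac{q^{(h_1'h_2'+k^2-k)/4}}{\{k\}!}\quad(\epsilon=1),\qquad
\frac{(-1)^kq^{-(h_1h_2+k^2-k)/4}}{\{k\}!}\quad(\epsilon=-1).
$$
\item At an extremum, the left and right labels are $h$ and $-h$. The weight is
$(-1)^{h^-}q^{h^2/8+h/4}$ at a maximum and $(-1)^{h^-}q^{-h^2/8+h/4}$ at a minimum.
\item At a switch, $h$ does not change. The weight is $\{h^+\}!/\{h^-\}!$ from
over to under, and $\{h^-\}!/\{h^+\}!$ from under to over.
\end{itemize}

\begin{lemma}
\label{lem.state}
The product $T$ of the local weights is a term. Its sum is
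$\pm q^{f(n^2-1)/4}J_K(n)$, where $f$ is the writhe of the diagram.
\end{lemma}

The other common convention inverts $q$. This replaces $K$ by its mirror image,
and does not affect Theorem \ref{thm.1}.

\begin{proof}
We use the presentation of $U_q(\mathfrak{sl}_2)$ in \cite[Ch.4]{Oh}, in which
$\Delta\mathsf E=\mathsf E\otimes q^{\mathsf H/2}+1\otimes\mathsf E$ and the
$R$-matrix is
$$
q^{\mathsf H\otimes\mathsf H/4}\sum_{k\ge0}\frac{q^{k(k-1)/4}}{\{k\}!}
(\{1\}\mathsf E)^k\otimes(\{1\}\mathsf F)^k .
$$
The inverse of the sum is obtained by replacing $q^{k(k-1)/4}$ with
$(-1)^kq^{-k(k-1)/4}$. The $n$-dimensional module has a weight basis $z_h$, with
$\mathsf Ez_h=[h^-]z_{h+2}$ and $\mathsf Fz_h=[h^+]z_{h-2}$. On over arcs use the
basis $z_h/\{h^-\}!$, in which $\{1\}\mathsf E$ is a shift. On under arcs use
$z_h/\{h^+\}!$, in which $\{1\}\mathsf F$ is a shift. This gives the weights of
crossings and switches.

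In the first basis, the invariant pairing $\phi(h)$ of the weights $h$ and $-h$
satisfies $\phi(h+2)=-q^{(h+2)/2}\phi(h)$. Up to a common normalization and a sign
depending on $n$, this pairing and its inverse are the weights of the extrema. So
the sum over the states with all $k\ge0$ and all $|h|\le n-1$ is as stated.

It remains to see that the denominators alone impose these inequalities. They
give $k\ge0$. Orient an over arc, and change the sign of $h$ where it descends.
The resulting label is nondecreasing along the arc. The denominators at its two
ends say that it starts at $1-n$ or more, and ends at $n-1$ or less. Under arcs
are treated in the same way.

The forms $A_j$ are $k$ at a crossing, with $c_j=0$. At a switch they are
$(n\pm h)/2$ for a denominator $\{h^\pm\}!$ and $-(n\pm h)/2$ for a numerator
$\{h^\pm\}!$, with $c_j=-1/2$. Together they determine $n$ and all labels.
\end{proof}

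\subsection{The equations of a vertex}

Consider a pair $w=(u,\nu)$ for this term. Here $u$ consists of $m=n(w)$ and real
labels $h,k$ that obey the linear constraints. There is one number $\nu$ at each
crossing, and there are two, $\nu_-$ for the denominator and $\nu_+$ for the
numerator, at each switch.

The labels $h$ form a flow. So we can assign numbers $\beta$ to the regions of the
diagram with $h=\beta_R-\beta_L$, where $R$ and $L$ are the regions to the right
and to the left of a segment. At a crossing, let $\beta_0,\beta_2,\beta_1,\beta_1'$
belong to the left, right, lower and upper regions. Then
\begin{equation}
\label{eq.diag}
\beta_1+\beta_1'=\beta_0+\beta_2-2\epsilon k .
\end{equation}

\begin{lemma}
\label{lem.eq}
The pair $w$ lies in $W$ if and only if $\sum_{\rm switches}(\nu_--\nu_+)=4am$ and
one can assign numbers $\lambda$ to the over and under arcs so that
\begin{align}
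\label{eq.cross}
\lambda_1+\lambda_2&=\beta_0+\beta_2-\epsilon k-2\nu &&\text{at every crossing},\\
\label{eq.switch}
\lambda_1+\lambda_2&=\beta_L+\beta_R-2\nu_--2\nu_+ &&\text{at every switch}.
\end{align}
Here $\lambda_1$ and $\lambda_2$ belong to the two arcs that meet there.
\end{lemma}

\begin{proof}
The first condition is the $n$-component of \eqref{eq.W}. The other components say
that $u$ is a critical point of $G=Q+\sum_j\nu_jA_j$, with $n$ and $\nu$ fixed. By
Lagrange multipliers, this holds if and only if there are numbers $\theta$ on the
segments such that each local summand of $G$ has differential
$\sum_{\rm above}\theta\,dh-\sum_{\rm below}\theta\,dh$. With primes for the upper
segments, these conditions read
$$
\begin{array}{llll}
\epsilon=1: & 4(\theta_1'-\theta_1)=h_2', & 4(\theta_2'-\theta_2)=h_1', &
4(\theta_1'-\theta_2')=h_2'-h_1'+k+2\nu,\\[2pt]
\epsilon=-1: & 4(\theta_1'-\theta_1)=-h_2, & 4(\theta_2'-\theta_2)=-h_1, &
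4(\theta_1'-\theta_2')=-k+2\nu
\end{array}
$$
at a crossing, and $4(\theta_{\rm right}-\theta_{\rm left})=h$ at an extremum. At a
switch they read $4(\theta_{\rm over}-\theta_{\rm under})=2\nu_-+2\nu_+$.

Put $\lambda=\beta_L-4\theta$ on over segments and $\lambda=\beta_R+4\theta$ on
under segments. The first two columns and the equations at the extrema say that
$\lambda$ is constant along each arc. The remaining equations become
\eqref{eq.cross} and \eqref{eq.switch}.
\end{proof}

Suppose now that $w$ is admissible and $m>0$. By \eqref{eq.diag} and
\eqref{eq.cross}, at a crossing
\begin{equation}
\label{eq.four}
\text{the largest of }\ \beta_0+\beta_2,\quad \beta_1+\beta_1',\quad
\lambda_1+\lambda_2\ \text{ occurs at least twice.}
\end{equation}
Put $\mu=\max(m,|h|)$. At a switch, let $e\ge0$ be the sum of the two numbers
$e_j(w)$. Then \eqref{eq.switch} becomes
\begin{equation}
\label{eq.sw2}
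\lambda_1+\lambda_2=\beta_L+\beta_R+\mu-2e,\qquad e=0\text{ unless }|h|=m .
\end{equation}
Finally, the definition of the exponent gives
\begin{equation}
\label{eq.B}
2B(w)=\sum_{\rm extrema}\frac h2-\sum_{\rm crossings}\max(\epsilon k,0)
-\sum_{\rm switches}e .
\end{equation}

\subsection{The surface of a vertex}

Let $M$ be the exterior of $K$. Write $S^3$ as the union of $S^2\times[0,1]$,
which contains $K$, and two balls. On each level sphere mark two {\em poles}, one
in front of the diagram and one behind it. Join them by disjoint {\em lines}, one
through each interval in which the level meets a region. The interval through
infinity gives the {\em outer line}, which we keep fixed. The lines cut the level
into bigons, each punctured once by $K$.

\begin{proposition}
\label{prop.surface}
Let $w$ be a vertex. There is a compact surface $F$, properly embedded in $M$ and
without closed components, with the following properties.
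\newline
{\rm (a)} $\pt F$ meets every meridian transversely in $m>0$ points.
\newline
{\rm (b)} The height function on $F$ is Morse, with distinct interior critical
values. Near an extremum of $K$, $F$ consists of $m$ parallel half-disks, hanging
from a maximum or rising from a minimum.
\newline
{\rm (c)} No arc of $F$ in a regular level cuts off from that level a disk free of
punctures and poles.
\newline
{\rm (d)} $F$ meets the outer line of every level in the same number
$\beta_\infty$ of points, and $\chi(F)-2\beta_\infty=2m\,B(w)$.
\end{proposition}

\begin{proof}
{\em Step 1: the levels.} Choose rational $\beta$ and $\lambda$, and multiply all
data by a positive integer $m$ that makes them even integers. From now on
$h,k,e,\beta,\lambda$ refer to $mw$. In a bigon with label $h$, draw the following
{\em standard system} of arcs.
\begin{itemize}
\item If $|h|\le m$, join the puncture to the left side by $(m-h)/2$ arcs and to
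the right side by $(m+h)/2$ arcs.
\item If $|h|>m$, join it by $m$ arcs to the side with the larger $\beta$. Add
$(|h|-m)/2$ {\em turning arcs}, which start and end on that side and enclose the
puncture.
\item Add $x$ {\em through arcs} from left to right in front of these, and $y$
behind them.
\end{itemize}
The two sides together carry $\mu+2x+2y$ endpoints. A loop based at the front pole
around the puncture meets the system in $\mu+2x$ points. The loop based at the back
pole meets it in $\mu+2y$ points.

Use the front loop on over segments and the back loop on under segments. Define $x$
and $y$ so that this loop is met $\lambda$ times, and the sides $\beta_L$ and
$\beta_R$ times. Adding $2$ to every $\beta$ and $\lambda$ preserves all equations
and adds $1$ to $x$ and $y$. So we may assume $x,y\ge0$. The loop cuts the bigon
into a triangle, in which the arcs are normal, and a punctured monogon, in which
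they depend only on $m$ and $\lambda$.

{\em Step 2: joining the levels.} Away from crossings, switches and extrema, $F$ is
a product.

At a crossing, carry the two monogons along. The two triangles below form a
quadrilateral, whose sides are met $\beta_0,\lambda_1,\beta_2,\lambda_2$ times and
whose diagonal is met $\beta_1$ times. The two triangles above form the same
quadrilateral with the other diagonal. These four triangles are the faces of a
tetrahedron. By \eqref{eq.four}, the normal curves on its boundary bound normal
triangles and normal quadrilaterals of at most one type. By \eqref{eq.diag},
exactly $\max(\epsilon k,0)$ of the quadrilaterals miss both diagonals. Each of
these is a saddle, which exchanges two opposite corner arcs for the other two. The
other disks are swept out without critical points.

At a switch, \eqref{eq.sw2} says that the two systems differ by moving $e$ through
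arcs from one side of the puncture to the other. If $e>0$, all $m$ arcs from the
puncture go to the same side, say the right, and there are no turning arcs. Join
the nearest through arc behind the puncture to the frontmost of these $m$ arcs, by
a band passing to the left of the puncture. This saddle moves one through arc to the
front. The opposite move is symmetric. So $e$ saddles suffice.

At a maximum, the systems in the two bigons are mirror images. As long as $h<m$,
join an arc to its mirror image by a saddle. Use the outermost turning arc if there
is one, and otherwise the frontmost arc from the puncture to the far side. This keeps
the system standard and raises $h$ by $2$. When $h\ge m$, the two punctures are
joined by $m$ parallel arcs and surrounded by $(h-m)/2$ circles. Cap these with
half-disks and disks. Minima are treated upside down.

Above and below $K$ there remain $\beta_\infty$ parallel circles, which we cap with
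disks in the two balls. This gives a surface with properties (a) and (b).

Up to isotopy, and apart from circles about to be capped, every regular level
carries a standard system. A disk as in (c) would be cut by the lines. Some outermost
piece would then be bounded by an arc that returns to the same side of a bigon
without enclosing the puncture. There is no such arc, so (c) holds.

To compute $\chi(F)$, count $1$ for a capping disk, $1/2$ for a half-disk and $-1$
for a saddle. An extremum contributes $m/2+(h-m)/2=h/2$, whether or not $h<m$.
Comparison with \eqref{eq.B} gives (d).

{\em Step 3: closed components.} Let $F'$ be a closed component. Its intersection
numbers with the lines and loops are numbers $\beta$ and $\lambda$ on the regions and
arcs. They define labels $h$, and by \eqref{eq.diag} and \eqref{eq.cross} they define
$k$ and $\nu$ at the crossings. At a switch, $F'$ has no saddle and consists of
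through and turning arcs. So \eqref{eq.switch} holds for $F'$ with
$\nu_-=\nu_+=-|h|/4$. By Lemma \ref{lem.eq} we obtain $w'\in W$ with $n(w')=0$.

We check that $w'\in C_w$. At a crossing, $(k,\nu)$ depends linearly on the six
intersection numbers and vanishes on normal triangles. So it is proportional to the
number of quadrilaterals. At a switch where $F'$ has no turning arc, both pairs
$(A_j,\nu_j)$ vanish for $w'$. If it has one, then $|h|>m$ for $F$, and $h$ has the
same sign for $F$ and $F'$. Then each $A_j$ has the same sign for $w$ and $w'$, and
$\nu_j=-|A_j|/2$ for both.

Since $C_w$ is the ray through $w$ and $n(w')=0$, we conclude that $w'=0$. So $F'$
has no turning arcs and no quadrilaterals, and its only critical points lie in the two
balls. It therefore contributes $0$ to $\chi(F)-2\beta_\infty$. Discarding all closed
components preserves (a)--(d).
\end{proof}

\subsection{Proof of Theorem \ref{thm.1}(a)}
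\label{sub.proofa}

Fix a residue class on which $a_K,b_K,c_K$ are constant. The framing factor in Lemma
\ref{lem.state} does not change the linear coefficient of the degree. So Theorem
\ref{thm.2} and Proposition \ref{prop.surface} give a surface $F$ with
\begin{equation}
\label{eq.main}
2b_K(n)\le\frac{\chi(F)-2\beta_\infty}{m}.
\end{equation}
Every component of $F$ has boundary, and by (a) every boundary curve is essential in
$\pt M$. Since $K$ is nontrivial, no component is a disk. Hence $\chi(F)\le0$. \qed

\section{Thin position}
\label{sec.thin}

We use three known results. The first is Gabai's lemma \cite[Lem.4.4]{Gab}, see also
\cite[Sec.1]{GoLu}. It does not require $F$ to be incompressible. The preliminary
isotopy of $F$ in those references serves only to achieve (a) and (b).
\begin{itemize}
\item[(G)] Let $K$ be a nontrivial knot in thin position, and let $F\subset M$ satisfy
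(a) and (b) of Proposition \ref{prop.surface}. Then there is a regular level $P$ that
meets $K$, such that no arc of $F\cap P$ is parallel in $F$ to $\pt F$.
\item[(S)] If an element of the group of a nontrivial knot lies outside the peripheral
subgroup and has a nontrivial power inside it, then the knot is a torus knot or a cable
knot \cite{Si}.
\item[(OZ)] Let $l_1,l_2$ be coprime positive integers. Follow the orbit of
$i\mapsto i+l_1$ once around $\BZ/(l_1+l_2)$, writing $X$ for $i\in\{1,\dots,l_1\}$ and
$Y$ otherwise. The resulting word is part of a basis of the free group on $X,Y$
\cite{OZ}.
\end{itemize}

Assume that $K$ is nontrivial, and neither a torus knot nor a cable. Carry out Section
\ref{sec.surf} with $K$ in thin position. Let $F$ satisfy \eqref{eq.main}, and let $P$
be given by (G). Number the punctures of $P$ by $\BZ/2r$, in their order along $K$. The
direction in which $K$ crosses $P$ depends only on the parity of this number. There are
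$rm$ arcs in $F\cap P$. Call an arc {\em good} if it misses the outer line. At most
$\beta_\infty$ arcs are not good.

\begin{lemma}
\label{lem.parallel}
There do not exist $2r$ consecutive parallel arcs of $F\cap P$ in $F$ that are all good.
\end{lemma}

\begin{proof}
Suppose that $\alpha_1,\dots,\alpha_{2r}$ are such arcs. They cross a rectangle in $F$
from a side $\sigma_0\subset\pt F$ to a side $\sigma_1\subset\pt F$. By (a), we may
number so that $\alpha_i$ starts at the puncture $i$. It then ends at $l-i$ for all $i$,
or at $l+i$ for all $i$, with $0\le l<2r$. Along $\alpha_i$, the part of $F$ that faces
$\alpha_{i+1}$ lies on one side of $P$. So $l$ is odd in the first case and even in the
second.

In the first case there is $i<2r$ with $2i+1\equiv l\pmod{2r}$. Both $\alpha_i$ and
$\alpha_{i+1}$ join the punctures $i$ and $i+1$. When the neighborhood of $K$ is shrunk
to $K$, the rectangle between them becomes a M\"obius band. Its boundary lies in $P$, and
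it is transverse to $P$ there. So the band gives its boundary the framing $0$. But a
M\"obius band in $S^3$ gives its boundary a framing congruent to $2$ modulo $4$.

In the second case the $\alpha_i$ form disjoint directed cycles in $P$, which pass
through all punctures and miss the outer line. Each cycle bounds a disk that misses the
outer line. An innermost such disk $\Delta$ has no puncture or pole in its interior. If
$l=0$, this contradicts (c). So $l>0$.

The punctures on $\pt\Delta$ all have the same parity. Hence the corners of
$\Delta\cap M$ all run from $\sigma_1$ to $\sigma_0$ in the same direction along
meridians. For each $i\in\BZ/2r$, let $\kappa_i$ be the arc of the $i$-th meridian that
runs from $\sigma_1$ to $\sigma_0$ in this direction. The arcs $\kappa_i$ and
$\kappa_{i+1}$ are parallel whenever both $\sigma_0$ and $\sigma_1$ join these two
meridians, that is, unless $i=l$ or $i=2r$.

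Use $\sigma_0$ as a base point. Let $X$ and $Y$ be the loops that cross the rectangle and
return along $\kappa_1$ and $\kappa_{2r}$ respectively. Then $Y^{-1}X$ is peripheral, and
it winds exactly once along $K$. Put
$$
l_1=l/\gcd(l,2r),\qquad l_2=(2r-l)/\gcd(l,2r).
$$
The boundary of $\Delta\cap M$ spells the word in (OZ), up to a cyclic permutation. That
word is therefore trivial in $\pi_1(M)$. The quotient of the free group by it is infinite
cyclic, so $X=z^{l_2}$ and $Y=z^{-l_1}$ for some $z\in\pi_1(M)$. Now
$z^{l_1+l_2}=Y^{-1}X$. Since $l_1+l_2\ge2$ and $Y^{-1}X$ winds once along $K$, the
element $z$ is not peripheral. This contradicts (S).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.1}(b)]
No component of $F$ is a disk. None is a M\"obius band either: its core would be a square
root of a primitive peripheral element, contrary to (S).

Divide the $rm$ arcs into families of arcs parallel in $F$. Suppose that a family has $i$
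arcs that are not good. On an annulus the family is cyclic and has at least $2r$ arcs, so
by Lemma \ref{lem.parallel} it has at most $2ri$ arcs. On any other component it has at
most $2r(i+1)$ arcs. A surface of Euler characteristic $\chi<0$ carries at most $-3\chi$
disjoint, essential, pairwise nonparallel arcs. Summing over the families gives
$rm\le2r(-3\chi(F)+\beta_\infty)$. Hence
$$
m\le-6\big(\chi(F)-2\beta_\infty\big),
$$
and \eqref{eq.main} gives $b_K(n)\le-1/12$.
\end{proof}

\section{Computations}

The smallest example shows why Theorem \ref{thm.2} must single out vertices. Take the
round unknot with two switches on its left side. There is one label $h$, and
$T=q^{h/2}$ for $|h|\le n-1$, so the sum is $[n]$. For $a=0$, the admissible points with
$n(w)=1$ form a line, parametrized by $h$, with rays attached at $h=\pm1$. These two
points are the vertices. Their exponents $\pm1/2$ are those of the two summands
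$q^{\pm n/2}$ of $\{n\}$. The vertex $h=1$ gives parallel spanning disks. The points with
$h>1$ give these disks together with spheres, and their exponents $h/2$ are unbounded.

Theorem \ref{thm.1}(a) is sharp for torus knots. For part (b), consider the hyperbolic
pretzel knot $(-2,3,7)$. In our normalization, the formula of \cite{Ga:slopes} reads
$$
d_+J_K(n)=\frac{37}8n^2-\frac14n+O(1).
$$
So the best constant in Theorem \ref{thm.1}(b) lies between $-1/4$ and $-1/12$. We do not
know its value.

Finally, the vertices depend on $a$ but not on the residue class of $n$. For the pretzel
knot $(-5,4,3)$, Lee and van der Veen \cite{LV} found a constant quadratic coefficient,
and a linear coefficient that drops when $5$ divides $n$. Thus $b_K(n)$ can be strictly
smaller than the largest exponent of a vertex.

\end{document}
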